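\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}

\newcommand\cR{{\mathcal R}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cK{{\mathcal K}}
\newcommand\cX{{\mathcal X}}
\newcommand\cA{{\mathcal A}}
\newcommand\inft{{}^{\frown}\infty}

\begin{document}

\title[The lattice embedding problem]{On the undecidability of the lattice embedding problem for the computably enumerable degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a given finite lattice can be embedded into the computably enumerable Turing degrees. This remains true for join-semidistributive lattices, and for embeddings that preserve the least element.
\end{abstract}

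\maketitle

\section{Introduction}

A large part of what is known about the partial order $\cR$ of the computably enumerable (c.e.) Turing degrees has come from asking which finite configurations occur in it. Every finite partial order does, so the existential theory of $\cR$ is decidable, whereas its $\exists\forall\exists$-theory is not~\cite{LNS98}. The sentences with two quantifier blocks ask whether every embedding of a given finite partial order extends to at least one of several larger ones. Slaman and Soare~\cite{SS01} gave a decision procedure for the case of a single larger order. Barmpalias, Cai, Lempp and Slaman~\cite{BCLS} took up the general case, which they call the Extendibility Question. They identified its chief obstacle as the following problem, which dates from the late 1960s.

\begin{qu}[Lattice Embedding Problem]\label{qu:lep}
Which finite lattices can be embedded into $\cR$, preserving joins and meets? Do they form a computable set?
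\end{qu}

The first embeddings came from the minimal pairs of Lachlan~\cite{La66} and Yates~\cite{Ya66}. Lerman and Thomason~\cite{Th71} embedded all finite distributive lattices, and Lachlan~\cite{La72} embedded the two nondistributive lattices with five elements. Lachlan and Soare~\cite{LS80} then found a lattice that cannot be embedded. Ambos-Spies and Lerman~\cite{AL86,AL89} isolated one general condition for nonembeddability and one for embeddability, and Lempp and Lerman~\cite{LL97} discovered an obstruction of a new kind. The strongest general result concerns lattices that are \emph{join-semidistributive}, meaning that $x\vee y=x\vee z$ implies $x\vee y=x\vee(y\wedge z)$.

\begin{thm}[Lerman~\cite{Le00}]
The finite join-semidistributive lattices that embed into $\cR$ form a $\Pi^0_2$ set.
\end{thm}

Lempp, Lerman and Solomon~\cite{LLS06} survey the attempts to make this criterion effective. They obtain a decision procedure for upper semilattices in which only two meets are specified. We show that there is no effective criterion in general.

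\begin{main}
No algorithm decides whether a finite lattice embeds into $\cR$. More precisely, from a Turing machine $M$ one can compute a finite list of finite join-semidistributive lattices such that:
\begin{enumerate}
\item if $M$ does not halt, some lattice on the list embeds into $\cR$ preserving the least element;
\item if $M$ halts, no lattice on the list embeds into $\cR$.
\end{enumerate}
\end{main}

An order embedding of a finite lattice fails to preserve joins and meets exactly when it extends to one of finitely many one-point extensions, each of which adds a bound for two elements that violates their join or meet. This gives the following consequence.

\begin{cor}
The existential theory of $\cR$ with join and the ternary meet relation is undecidable. So is the Extendibility Question, even when each larger order adds just one point, and hence so is the $\forall\exists$-theory of the partial order $\cR$.
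\end{cor}

For comparison, Miller, Nies and Shore~\cite{MNS04} proved undecidability at the $\forall\exists$ level with function symbols for join and meet in the language. We also point out that the strong minimal pair claimed in~\cite{BCLS} was shown not to exist by Cai, Liu, Liu, Peng and Yang~\cite{CLLPY}. Our proof is self-contained and uses neither paper. It leaves the following open.

\begin{qu}
Is the set of embeddable finite lattices $\Pi^0_2$-hard? Is the problem still undecidable for embeddings that preserve the greatest element?
\end{qu}

\section{Requirements and Priority Tree}

This section contains all the degree theory in the paper. We give one combinatorial condition that is sufficient for embeddability, and another that is necessary.

\subsection{Lattices and tables}

Let $J$ be a finite set of \emph{generators}, and let certain subsets of $J$ be called \emph{basic}. A union of basic sets, possibly empty, is \emph{feasible}. We write $Y^\circ$ for the largest feasible subset of $Y\subseteq J$. Under reverse inclusion the feasible sets form a lattice $L$, with meet $X\cup Y$ and join $(X\cap Y)^\circ$. Given sets $A_g$ for $g\in J$, we put $A^Y=\bigoplus_{g\notin Y}A_g$.

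A \emph{table} for $L$ is a linear order, whose elements we call \emph{rows}, together with feasible sets $F(s,t)$ for $s\le t$ such that $F(s,s)=\emptyset$ and:
\begin{itemize}
\item[(T1)] $F(s,u)\subseteq F(s,t)$ for $s\le u\le t$.
\item[(T2)] $F(s,t)\subseteq F(s,u)\cup F(u,t)$ for $s\le u\le t$.
\item[(T3)] If $X,Y$ are feasible and $F(s,t)\subseteq X\cup Y$, there is a finite \emph{chain} $s=v_0<\dots<v_m=t$ such that each $F(v_l,v_{l+1})$ is included in $X$ or in $Y$.
\end{itemize}
One should read $F(s,t)$ as the set of $g$ for which $A_g$ changes between times $s$ and $t$ on a number chosen by time $s$. Call $L$ \emph{tabular} if, whenever $Y$ is feasible and $g\in Y$, some table has rows $s<t$ with $g\in F(s,t)\subseteq Y$.

\begin{thm}\label{th:embed}
A tabular lattice is join-semidistributive and embeds into $\cR$ preserving the least element.
\end{thm}

For the first claim, suppose $(X\cap Y)^\circ=(X\cap Z)^\circ=U$ and $g\in(X\cap(Y\cup Z))^\circ$. Take a table with $g\in F(s,t)\subseteq X\cap(Y\cup Z)$, and a chain for $Y,Z$. If $F(s,v_l)\subseteq U$, then the feasible set $F(s,v_{l+1})$ is included in $X$, and by (T2) in $Y$ or $Z$. Hence it is included in $U$. By induction $g\in U$, as required.

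\subsection{List of requirements and priority tree}

To prove the second claim we enumerate sets $A_g$ so that $X\mapsto\deg(A^X)$ is an embedding. It suffices to meet the requirements
\begin{align*}
\mathcal J:&\quad A_g\le_T A^Y &&(g\notin Y^\circ),\\
\mathcal M:&\quad \Phi(A^X)=\Psi(A^Y)=f\text{ total}\ \Rightarrow\ f\le_T A^{X\cup Y} &&(X,Y\text{ feasible}),\\
\mathcal D:&\quad A_g\ne\Theta(A^Y) &&(g\in Y,\ Y\text{ feasible}).
\end{align*}
Each level of the tree is assigned to one $\mathcal M$- or $\mathcal D$-requirement. An $\mathcal M$-node has outcomes $\infty<\mathrm{fin}$, and a $\mathcal D$-node has one outcome.

Let $\alpha$ be a $\mathcal D$-node for $g,Y,\Theta$. Let $\tau_0\subset\dots\subset\tau_{n-1}$ be the $\mathcal M$-nodes with $\tau_i\inft\subseteq\alpha$, where $\tau_i$ works for $X_i,Y_i$. Take a table with $g\in F(s,t)\subseteq Y$ and put $I_n=\{s,t\}$. Obtain $I_i$ from $I_{i+1}$ by adding a chain for $X_i,Y_i$ between any $u<v$ in $I_{i+1}$ with $F(u,v)\subseteq X_i\cup Y_i$. Finite data with these properties can be found by search. We identify $I_0$ with $\{0,\dots,N\}$.

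During an \emph{attempt}, which lasts until $\alpha$ is initialized, $\alpha$ has a position $p\in I_0$ and balls $b_0<\dots<b_p$. It is \emph{held at} $\tau_i$ if $p\in I_i\setminus I_{i+1}$. To \emph{move}, $\alpha$ enumerates $b_s$ into $A_h$ for all $s\le p$ and $h\in F(s,p+1)$, appoints a large ball $b_{p+1}$, and takes position $p+1$.

At each stage we descend from the root, for at most as many steps as the stage number.
\begin{itemize}
\item At an $\mathcal M$-node $\tau$, go to outcome $\mathrm{fin}$ unless the stage is $\tau$-expansionary. If it is, and some node is held at $\tau$, the strongest such node moves and the stage ends. Otherwise go to outcome $\infty$.
\item At a $\mathcal D$-node with no current attempt, appoint a large $b_0$, take position $0$, and end the stage. If the position is $0$ and $\Theta(A^Y;b_0){\downarrow}=0$, move and end the stage. Otherwise continue.
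\end{itemize}
A node that acts initializes all nodes below it or to its right. If no node acts, we initialize the nodes to the right of the last one visited.

Every attempt begins with a visit and makes finitely many moves. By the usual induction there is a true path of leftmost nodes visited infinitely often, and its nodes are initialized finitely often. It passes through $\tau\inft$ whenever $\tau$ lies on it and has infinitely many expansionary stages. No node is held forever at such a $\tau$.

\emph{The requirements $\mathcal D$.} Consider the last attempt of a $\mathcal D$-node on the true path. If it never moves, then $b_0\notin A_g$ and $\Theta(A^Y;b_0)\neq0$. If it moves, it reaches $N$, so $b_0$ enters $A_g$. The computation $\Theta(A^Y;b_0)=0$ survives, because $F(0,N)\subseteq Y$ and all later balls exceed its use.

\emph{The requirements $\mathcal J$.} Let $g\notin Y^\circ$. We can decide whether a number is ever a ball $b_s$ of some attempt. If it is, use $A^Y$ to find $t\ge s$ such that the ball $b_t$ of this attempt lies in no $A_h$ with $h\notin Y$. The last ball of the attempt is an example. For each later position $t'$ that is reached, $F(t,t')\subseteq Y$, so $g\notin F(t,t')$. By (T2), $b_s\in A_g$ if and only if $g\in F(s,t)$.

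\emph{The requirements $\mathcal M$.} Let $\tau$ be on the true path with $\Phi(A^X)=\Psi(A^Y)=f$, and ignore stages up to the last initialization of $\tau\inft$. There is an $i$ with $\tau=\tau_i$ for all $\mathcal D$-nodes $\alpha\supseteq\tau\inft$.

While such an $\alpha$ has a position outside $I_{i+1}$, no other node extending $\tau\inft$ acts, and $\alpha$ is not initialized. Indeed, $\tau\inft$ is not visited, and weaker nodes were initialized by the last move of $\alpha$. Stronger nodes have been idle since the attempt began, when they were not held at or above $\tau$.

Given $x$, find a stage $r_0$ at which $\tau\inft$ is visited with length of agreement above $x$. Let $\cA$ be the finite set of attempts by nodes extending $\tau\inft$ that exist at the beginning of this stage. Using $A^{X\cup Y}$, find a stage $r\ge r_0$ at which $\tau\inft$ is visited and the newest ball of each surviving attempt in $\cA$ lies in no $A_h$ with $h\notin X\cup Y$. We claim that the common value of the two computations at $x$ at stage $r$ is $f(x)$.

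Nodes to the right of $\tau\inft$ are initialized at each expansionary stage, so they never destroy a computation present at such a stage. An attempt below $\tau$ that begins later than those in $\cA$, with outcome $\infty$ at $\tau$, has balls above the two uses present at its beginning. Those two computations stay intact as long as it lasts. So only attempts in $\cA$ matter, and these act one after another, in order of increasing strength.

Let one of them have position $s$ at stage $r$, and last position $t$. Then $s,t\in I_{i+1}$, and $F(s,t)\subseteq X\cup Y$ by the choice of $r$. So there is a chain $v_0<\dots<v_m$ from $s$ to $t$ in $I_i$. The attempt leaves each $v_l$ at a $\tau$-expansionary stage. Say $F(v_l,v_{l+1})\subseteq X$. By (T2), until $v_{l+1}$ is reached, the balls $b_0,\dots,b_{v_l}$ enter only sets $A_h$ with $h\in X$, and all later balls exceed the current uses. Hence $\Phi(A^X;x)$ survives to the first expansionary stage after $v_{l+1}$ is reached. The common value therefore never changes after stage $r$. This proves Theorem~\ref{th:embed}.

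\subsection{What an embedding provides}

An embedding yields only an approximate table, with several levels. To allow for embeddings that do not preserve the least element, we add to $J$ a generator $o$ that belongs to no basic set.

\begin{lem}[Levels]\label{lem:levels}
Suppose that $L$ embeds into $\cR$, that $Q$ is feasible, and that $a\in Q$. For every $n$ there are finite sets of stages $S_0\supseteq\dots\supseteq S_n$ and a relation ``$g$ \emph{hits} $s$ at level $k$ at step $z$'', for $g\in J$, $s\in S_k$ and $s<z\in S_0$, with the following properties. Here $F_k(s,t)$ is the set of generators that hit $s$ at level $k$ at some step in $(s,t]$.
\begin{itemize}
\item[(L1)] A hit on $s$ at level $k$ at step $z$ is also a hit on $s'$ at level $k'$, whenever $k\le k'$, $s'\in S_{k'}$ and $s\le s'<z$.
\item[(L2)] If $s\in S_{k+1}$ and $o\notin F_{k+1}(s,t)$, then $F_k(s,t)\subseteq F_{k+1}(s,t)^\circ$.
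\item[(L3)] Let $s<t$ lie in $S_{k+1}$, and let $\cX$ be a nonempty family of feasible sets with $F_{k+1}(s,t)\subseteq\bigcup\cX$. Then there is a chain $s=v_0<\dots<v_m=t$ in $S_k$ such that each $F_k(v_l,v_{l+1})$ is included in a member of $\cX$.
\item[(L4)] If $F_k(s,v)\ne\emptyset$ and $v\in S_{k+1}$, then every hit on $s$ at a step after $v$, at any level, is a hit on $v$ at level $k+1$.
\item[(L5)] There are $s_0<N$ in $S_n$ with $a\in F_0(s_0,N)$ and $F_n(s_0,N)\subseteq Q$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\iota$ be the embedding and let $A_g$ be a c.e.\ set of degree $\iota((J\setminus\{g\})^\circ)$. Then $A^Y$ has degree $\iota(Y^\circ)$ whenever $o\notin Y$. For such $Y$ and $g\notin Y^\circ$, fix a reduction $\Gamma_{g,Y}(A^Y)=A_g$. We use only a computable sequence of stages at each of which all these reductions agree with the current $A_g$ on all numbers up to the previous stage. Uses at stage $s$ are at most $s$.

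By recursion on $k$, and uniformly in $w$, we define a computable set $S_k(w)$ containing almost all stages. We also define computable numbers $\lambda_k(w,s)\le s$ for $s\in S_k(w)$, which are nondecreasing in $s$ and eventually constant. Let $S_0(w)$ consist of the stages above $w$, and let $\lambda_0(w,s)=w+1$.

Given level $k$, we define a function $f_\cX(w,m)$ for each $\cX$. For fixed $w,m$, each $X\in\cX$ has a reference stage $v_X$, initially the first stage in $S_k(w)$. Call $X$ \emph{broken} if some $A_g$ with $g\notin X$ has changed below $\max(m,\lambda_k(w,v_X))$ since $v_X$. At each $s\in S_k(w)$, increase the value $f_\cX(w,m)$, initially $0$, if all members of $\cX$ are broken. Then reset $v_X$ to $s$ for each broken $X$.

Each $v_X$ settles, $A^X$ can tell when it has settled, and $f_\cX(w,m)$ never changes after that. So $f_\cX$ is total and computable from every $A^X$ with $X\in\cX$. It has c.e.\ degree, since it is approximated from below. As $\iota$ preserves meets, there is a reduction $\Delta_\cX(A^{\bigcup\cX})=f_\cX$.

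Let $S_{k+1}(w)$ consist of those $s\in S_k(w)$ at which all $\Gamma_{g,Y}$ give the current values below $\lambda_k(w,s)$, and all $\Delta_\cX(w,m)$ with $m\le\lambda_k(w,s)$ give the current values. Let $\lambda_{k+1}(w,s)$ be the maximum of:
\begin{itemize}
\item its own earlier values, and $\lambda_k(w,s)$;
\item the uses of these computations;
\item the last stage up to $s$ at which some $A_g$ changed below $\lambda_k(w,s)$.
\end{itemize}
This is eventually constant.

Given $w$, the oracle $A^Q$ can find $s_0\in S_n(w)$ after which no $A_g$ with $g\notin Q$ changes below $\lambda_n(w,s_0)$. Since $A_a\not\le_T A^Q$, some $w$ enters $A_a$ after this stage. Fix this $w$ and a still later $N\in S_n(w)$, and let $S_k=S_k(w)\cap[s_0,N]$. Say that $g$ hits $s$ at level $k$ at step $z$ if $A_g$ changes below $\lambda_k(w,s)$ between the stage preceding $z$ and $z$.

Properties (L1) and (L5) are immediate. For (L2), put $Y=F_{k+1}(s,t)$. If $g\notin Y^\circ$, the computations of $\Gamma_{g,Y}$ below $\lambda_k(w,s)$ persist from $s$ to $t$ and agree with $A_g$ at both stages, so $g\notin F_k(s,t)$. The hypothesis of (L4) gives $\lambda_{k+1}(w,v)>s\ge\lambda_j(w,s)$ for every level $j$ of $s$.

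For (L3), put $m=\lambda_k(w,s)$. The computation $\Delta_\cX(w,m)$ persists from $s$ to $t$, so $f_\cX(w,m)$ does not increase in $(s,t]$. Hence at each $s'\in S_k\cap(s,t]$ some $X$ is unbroken, and then $F_k(\max(v_X,s),s')\subseteq X$. Working backward from $t$ produces the chain.
\end{proof}

\subsection{The two conditions in a historical context}

The proof of Theorem~\ref{th:embed} puts Lachlan's traces~\cite{La72} and Lerman's pinball machine~\cite{Le73} on a tree, and tables play a role similar to the blocks of~\cite{Le00}. Finite tables correspond to representations in Tamari lattices, whose sublattices are studied in~\cite{SW13}; our tables will be infinite. The proof of Lemma~\ref{lem:levels} nests auxiliary functions in the manner of the nonembedding arguments in~\cite{LS80,LL97}.

\section{Overview of the Strategies and Their Conflicts}

We shall design a lattice whose tables must record a run of a machine. This section is informal, and nothing later depends on it.

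\subsection{Rows and locks}

Picture a table as a growing list of rows. Each row starts with a \emph{prime}, which fixes its type. From time to time a \emph{token} is added to all rows in a final segment. By (T3), a row that has received tokens needs certain later rows to remain as they are.

For each \emph{mode} $\nu$ there are two types of row, $C_\nu$ and $D_\nu$, which must be prepared alternately before $\nu$ can pass over them. If another token has already been added to these rows, the preparation is impossible, because it destroys later rows that earlier ones depend on. The other token has then \emph{locked} this stretch of the table against $\nu$. A letter is stored as a stretch that is locked against all modes except those that may read it.

\subsection{Obligations}

Every row must receive a certain generator $a$ in the end, and some rows can do so only after one of a given set of modes has passed over them. By locking all but one of those modes we force the remaining one to be used. In this way, reading a letter forces writing a letter, and writing a word forces reading it.

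Nothing prevents a table from reading letters that were never written, so the simulated machine suffers insertion errors. For such machines it is still undecidable whether some run accepts infinitely often, by an idea of Mayr~\cite{Ma03} and of Ouaknine and Worrell~\cite{OW06}.

\subsection{The main conflict}

Each use of (L3) costs a level, but there is no bound on the number of steps between two acceptances. So we cannot derive each word from the preceding one. Instead, two special families of rows force certain fixed chains to keep advancing. Each new word is derived from those chains, always at the same level.

\section{Construction}

\subsection{Programs}

A \emph{program} is a finite directed graph of \emph{instructions}. Each instruction reads at most one letter and writes at most one letter. It has a \emph{channel} in $\mathbb Z_3$ and is \emph{regular} or \emph{special}, and both attributes are constant along edges. Some instructions are \emph{final}. One special instruction of channel $1$, the \emph{start instruction}, reads a letter $*$ that occurs in no other instruction.

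A \emph{pass} is a path from an instruction that reads a letter to a final instruction. We require that every pass writes a nonempty word in which consecutive letters differ, and that it ends with three instructions that write nothing. A pass \emph{consumes} $b_1\dots b_m$ if its first instruction reads $b_m$ and $b_m\dots b_1$ is a subsequence of the word it reads.

In both kinds of run below, successive passes have channels $1,2,0,1,\dots$.
\begin{itemize}
\item In a \emph{faulty run}, the first pass consumes $*$, and each later pass consumes the word written by its predecessor.
\item In an \emph{exact run}, infinitely many passes are special, and these begin with the start instruction. Each pass after the first reads precisely the reverse of the word written by its predecessor, preceded by $*$ if the pass is special.
\end{itemize}

\begin{lem}[Programs]\label{lem:prog}
From a Turing machine $M$ one can compute a program that has an exact run if $M$ does not halt. If $M$ halts, there is a bound on the number of special passes in its faulty runs.
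\end{lem}

\begin{proof}
We may assume that $M$ has a one-way tape and visits every cell unless it halts. Write configurations on $m$ cells as words of length $m$. Let $Z_m$ be the initial one, with $Z_0$ empty. Consider the following rules.
\begin{itemize}
\item[(a)] $v\#1^n\to v'\#1^n$, if $M$ goes from $v$ to $v'$ within the same cells.
\item[(b)] $v\#1^n\to Z_{m-1}\#1^{n+1}$, if $v$ has $m$ cells and $M$ is about to leave them.
\item[(c)] $\#1^n\to Z_{n+1}\#$.
\end{itemize}
Let $T_0$ be a nondeterministic finite transducer that applies one rule, and let $T_1,\dots,T_5$ copy their input. Give $T_p$ channel $p\bmod3$. Tag each output letter with $p$ and with an alternating bit, and let $T_p$ read only letters tagged $p-1\bmod6$. Each transducer first reads an end marker. When it has finished reading and writing, it writes an end marker and makes three idle transitions, the last of which is final.

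Outputs of rule (c) are flagged. They are read only by a second, special copy of $T_1$, which has the start instruction as an optional first transition. The instructions of the program are the transitions of these transducers. Six reversals cancel, so six passes of an exact run apply one rule. If $M$ does not halt, rewriting from $Z_1\#$ uses (c) infinitely often and gives an exact run.

In a faulty run the end markers force each pass to traverse a whole transducer. So we get a sequence of rule applications in which each output is a subsequence of the next input. Length never decreases and (c) increases it. Suppose that $M$ halts within $m$ cells. After $m+1$ applications of (c) there are more than $m$ cells.

Assume that (c) is applied once more, and consider the last input before that with more than $m$ cells. Rule (b) must turn it into a word beginning with $Z_m\#$. From then on no cell can be inserted as long as there are $m$ cells, so the true computation is followed. It halts without leaving its cells, and then no rule applies. This is a contradiction.
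\end{proof}

\subsection{The lattice}

Fix the program for $M$. Split each instruction $I$ into two \emph{reading modes} $I^0,I^1$, of \emph{parity} $0$ and $1$, with the channel and kind of $I$. The mode $I^0$ reads what $I$ reads. The mode $I^1$ writes what $I$ writes, and is final if $I$ is. The successor of $I^0$ is $I^1$, and the successors of $I^1$ are the modes $\bar I^0$ with $I\to\bar I$.

The remaining modes form nine \emph{gadgets}:
\begin{itemize}
\item $W_j$ $(j\in\mathbb Z_3)$ consists of a mode $\beta_j$ and a mode $\omega_\tau$ for each reading mode $\tau$ of channel $j$. The gadget $W_0$ has one further mode $\omega_*$.
\item $P_i=\{\gamma_i^0,\gamma_i^1\}$ for $i=1,2$.
\item $U_j$ $(j\in\mathbb Z_3)$ and $V$ have two modes each.
\end{itemize}
Modes \emph{lock} and \emph{unlock} each other as follows, where $\tau$ is a reading mode of channel $j$ and parity $\varepsilon$.
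\begin{itemize}
\item $\tau$ unlocks its successors and, if it is final, the modes of $U_j$. It locks all modes of $W_j$ except $\omega_\tau$.
\item $\omega_\tau$ locks $\gamma_1^{1-\varepsilon}$, $\gamma_2^{1-\varepsilon}$ and all reading modes of channel $j-1$. If $\tau$ writes $b$, then $\omega_\tau$ also locks the modes of $U_{j+1}$ and the reading modes of channel $j+1$ that do not read $b$. In that case we say that $\omega_\tau$ \emph{writes $b$ on channel $j+1$}.
\item The modes of $V$ lock all modes of $W_0$ except $\omega_*$.
\item $\omega_*$ locks the modes of $U_1$ and all reading modes that do not read $*$. We say that it writes $*$ on channel $1$.
\end{itemize}

The generators are the primes, the tokens, and one more element $a$. The \emph{primes} are a \emph{pair} $C_\nu,D_\nu$ for each mode $\nu$, three \emph{$G$-primes} for each gadget $G$, and $x_j,x_j'$ for $j\in\mathbb Z_3$. Each mode $\nu$ gives three \emph{tokens} $\nu,\nu',\nu''$, and every token has a guard and a prerequisite:
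\[
\begin{array}{c|ccc}
\text{token}&\nu&\nu'&\nu''\\\hline
\text{guard}&C_\nu&C_\nu&D_\nu\\
\text{prerequisite}&\nu''&\nu''&\nu'
\end{array}
\]
A prime \emph{lacks} a token in exactly these cases.
\begin{itemize}
\item $C_\nu$ and $D_\nu$ lack $\nu,\nu',\nu''$ and every mode that locks or unlocks $\nu$.
\item The $G$-primes lack the modes of $G$.
\item $x_j$ and $x_j'$ lack the reading modes of channel $j$, the mode $\omega_*$, and every $\omega_\tau$ with $\tau$ not of channel $j$.
\end{itemize}

For a token $p$, let $\langle p\rangle$ consist of $p$ together with $\nu',\nu''$ for all $\nu$ that $p$ unlocks. For a prime $\pi$, let $[\pi]$ consist of $\pi$ and all tokens that $\pi$ does not lack. Let $[\pi,p]$ be $[\pi]\cup\langle p\rangle$, with the prerequisite of $p$ added if $\pi$ is the guard of $p$. Note that $[\pi,p]=[\pi]$ if $\pi$ does not lack $p$.

A nonempty family $\cQ$ of sets is \emph{admissible} if:
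\begin{itemize}
\item[(Q1)] Each member is the union of $\{a\}$ and some sets $[\pi,p]$, for a single prime $\pi$.
\item[(Q2)] A member that contains a $G$-prime contains a mode of $G$.
\item[(Q3)] For each $G$-prime $y$ and each $\nu\in G$, some member contains $y$ and omits $\nu$.
\end{itemize}
The lattice $L(M,\cQ)$ has as its basic sets all $[\pi]$, all $[\pi,p]$, and the members of $\cQ$.

The \emph{$g$-sets} of a generator $g$ are the single set $[g]$ if $g$ is a prime, the sets $[\pi,g]$ if $g$ is a token, and the members of $\cQ$ if $g=a$. Inspection of the basic sets shows that \emph{every feasible set containing $g$ includes a $g$-set}.

The list in the Main Theorem consists of those $L(M,\cQ)$, with $\cQ$ admissible, that are join-semidistributive. By Theorem~\ref{th:embed}, part (1) follows from the next result, whose proof occupies the rest of this section.

\begin{thm}\label{th:pos}
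If the program has an exact run, then $L(M,\cQ)$ is tabular for some admissible $\cQ$.
\end{thm}

\subsection{Strokes, witnesses and bundles}

We build linear orders made of rows and \emph{strokes}. A stroke has a \emph{threshold}, which is an earlier position in the order. It \emph{hits} the rows between its threshold and itself, and adds a fixed set to their \emph{contents}. This set is $[\pi]$ for a $\pi$-stroke, $\langle p\rangle$ for a $p$-stroke, and $\{a\}$ for an $a$-stroke. Let $F(s,t)$ be the content of $s$ when $t$ is reached. Then (T1) and (T2) hold.

To \emph{launch} a $\pi$-row is to append a row and a $\pi$-stroke that hits only this row. The row is \emph{pure} as long as its content is $[\pi]$. A $p$-stroke is \emph{permitted} at a row that contains the prerequisite of $p$, or a prime other than the guard of $p$. Prime strokes and permitted strokes keep contents feasible.

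A \emph{gap} is a cut of the rows into a nonempty initial and a nonempty final segment. The content of $s$ at a later gap $c$ is $F(s,v)$ for rows $v$ just after $c$. A generator $g$ in this content is a \emph{witness} for $s$ at $c$ if each $g$-set includes the content at $c$ of some row between $s$ and $c$, possibly $s$ itself. In particular, a row containing $\pi$ has witness $\pi$ if it is pure or is followed by a pure $\pi$-row.

\begin{lem}[Witnesses]\label{lem:wit}
If each row has a witness at each later gap, then \textup{(T3)} holds.
\end{lem}

\begin{proof}
Let $F(s,t)\subseteq X\cup Y$. By (T1), the rows in $[s,t]$ that can be reached from $s$ by a chain for $X,Y$ form an initial segment. If it omits $t$, it determines a gap $c$. A witness $g$ for $s$ at $c$ lies in $X$, say, and $X$ includes a $g$-set. Hence $F(v,v')\subseteq X$ for some reachable $v$ and some $v'\le t$ after $c$. This is a contradiction.
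\end{proof}

For a token $p$ with prerequisite $\bar p$, the \emph{bundle} $B(p)$ consists of $\omega$ many rounds, followed by a $p$-stroke that hits the whole bundle. Each round launches a row for every prime other than the guard of $p$, and then appends a copy of $B(\bar p)$. The substitution is carried through all finite depths.

All strokes in $B(p)$ are permitted. For every prime $\pi$, arbitrarily late rows have final content $[\pi,p]$; for the guard, these rows are launched in the copies of $B(\bar p)$. If a gap has no next row, the strokes just after it belong to ever smaller bundles, so they do not affect any fixed earlier row.

Every row $s$ has a witness at every later gap $c$. To see this, let $B(q)$ be the innermost bundle that contains $s$ and has $c$ in its interior or at its end. If $c$ is its end, then $q$ is a witness. Otherwise $s$ is pure, or it lies in a completed copy of $B(\bar q)$ that has not been hit since, and then $\bar q$ is a witness.

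Thus $B(p)$ followed by one more row is a table. These tables establish tabularity for primes and tokens. It remains to treat $a$.

\subsection{Steps and runs}

A \emph{step} for a token $p$ with threshold $\theta$ has four parts.
\begin{itemize}
\item[(i)] Launch an $\omega$-sequence of rows, cycling through the primes that lack $p$ other than its guard. Then launch one row for each prime that does not lack $p$.
\item[(ii)] Append $B(p)$ without its last stroke.
\item[(iii)] Append a $p$-stroke with threshold $\theta$.
\item[(iv)] Append a row, and then a stroke for the guard of $p$ whose threshold is the beginning of part (ii).
\end{itemize}
The rows of part (ii) are \emph{waste}, and all other rows are \emph{ordinary}. An ordinary row never receives a second prime. No later threshold will separate a waste row from the row in part (iv) of its step. So the content of the waste row always includes the content of that later row, and it inherits all its permissions and witnesses.

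To launch \emph{companions} is to launch one row for each prime that does not belong to a gadget. Let $\theta$ be the position just after a batch of companions, and let $\nu$ be a mode such that:
\begin{itemize}
\item[(R1)] Every ordinary $C_\nu$- or $D_\nu$-row after $\theta$ is pure or contains both $\nu'$ and $\nu''$.
\item[(R2)] In the batch before $\theta$, the companions whose primes lack $\nu$ are pure.
\end{itemize}
To \emph{run $\nu$ from $\theta$}, first perform steps for $\nu',\nu'',\nu',\dots$ alternately. Each time, put the threshold just after the last ordinary row beyond $\theta$ at which the stroke would not be permitted, or at $\theta$ if there is none. Stop after a $\nu''$-step with threshold $\theta$. Then perform a step for $\nu$ with threshold $\theta$.

Only finitely many ordinary rows of the two types are pure at the start, and each step after the first passes one more of them or reaches $\theta$. So the process ends. The last stroke is permitted because all ordinary $C_\nu$-rows after $\theta$ then contain $\nu''$.

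\subsection{The schedule}

Begin by launching companions. The position after them is the initial \emph{mark} of every gadget. To \emph{play} a mode of a gadget $G$, run it from the mark of $G$, launch companions, and move the mark of $G$ to the position after them.

Now follow the exact run. For a pass of channel $j$, go through its reading modes $\tau$ in order. For each $\tau$, of parity $\varepsilon$, do the following:
\[
\text{play }\beta_{j+2},\beta_{j+1},\beta_j;\qquad
\text{run $\tau$ from }\theta_\tau;\qquad
\text{play }\omega_\tau,\gamma_1^\varepsilon,\gamma_2^\varepsilon.
\]
After the pass, play a mode of $U_j$. If the next pass is special, also play a mode of $V$ and then $\omega_*$. Use the two modes of each $U_j$, and those of $V$, alternately.

The threshold $\theta_\tau$ is chosen as follows. In the first pass it is the initial mark. Later, if $\tau$ reads a letter written by the mode $\tau^-$ of the previous pass, then $\theta_\tau$ is the mark that $W_j$ had when $\tau^-$ was run. For the letter $*$, take $\tau^-$ to be the last mode of the previous pass. If $\tau$ reads nothing, keep the threshold of the preceding reading mode.

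We check (R1) and (R2) for each kind of mode.
\begin{itemize}
\item For $\beta_j$ and $\gamma_i^\varepsilon$, no mode that locks them has been run since the mark was set.
\item For $\omega_\tau$, only $\tau$ has been run since the mark was set, and no prime lacks both $\omega_\tau$ and a token of $\tau$. For $\omega_*$ the same holds with the intervening modes of $P_1,P_2,U_0,V$ in place of $\tau$.
\item For a mode of $U_j$, each row after the mark that was hit by a locking mode has since been hit by the final mode of the pass, which unlocks it. None of these strokes reached the companions at the mark.
\item The modes of $V$ are never locked. Apart from their own pairs, the companions in (R2) belong to the pairs of $W_0\setminus\{\omega_*\}$. No mode of $W_0\setminus\{\omega_*\}$, and no reading mode of channel $0$, has been run from a position before the mark of $V$ since that mark was set.
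\item Let $\tau$ be a reading mode of channel $j$. The companions at $\theta_\tau$ have been hit by no $\omega$-mode and, since they were launched, by no run of a mode of $W_j$ or $U_j$ or a reading mode of channel $j$. If $j=0$, they have not been hit by a mode of $V$ either. This gives (R2). After $\theta_\tau$, the only strokes that lock $\tau$ are those that wrote letters already read in this pass. The rows hit by them, or by earlier runs of $\tau$, have all been hit by the preceding reading mode, which unlocks $\tau$. This gives (R1).
\end{itemize}

Next we find witnesses, from the stroke (iii) of a step for $p$ up to the stroke (iii) of the next step. Rows launched in this period are pure or lie in a bundle, and waste rows have been dealt with. Let $s$ be any other row.

Suppose that $s$ contains $p$ and is not pure. Then $p$ is a witness. At the stroke (iii) this is shown by the rows of part (ii), and afterwards by the rows of parts (i) and (iv).

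Suppose that $s$ does not contain $p$. Then it precedes the threshold, and its prime lacks $p$. If this prime belongs to no gadget, then by (R1) and (R2), $s$ is pure or is followed by a pure companion of its type that is not hit.

If instead it is a $G$-prime, then $p\in G$, and $s$ was hit by exactly one earlier mode $\mu\in G$. This $\mu$ is a witness. For the $G$-primes use the rows in part (i) of that step for $\mu$. For the other primes that lack $p$ use the companions at the threshold. For all remaining primes use the pure rows in part (i) of the current step.

Finally, let $\cQ$ consist of the sets $\{a\}\cup Z$ such that $Z$ is the final content of ordinary rows launched in infinitely many steps. Each row with a $G$-prime that is ordinary receives exactly one mode of $G$. At least two modes of each gadget are played infinitely often, and every play hits rows of all three primes. So $\cQ$ is admissible.

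Discard an initial segment, so that the final content of every remaining ordinary row yields a member of $\cQ$. Append an $a$-stroke that hits all rows, and then a last row. Contents remain feasible, and $a$ is a witness for every row at the last gap. By Lemma~\ref{lem:wit} we have a table in which each member of $\cQ$ occurs as some $F(s,t)$. This proves Theorem~\ref{th:pos}.

\section{Verification}

Part (2) of the Main Theorem follows from Lemma~\ref{lem:prog} and the next result.

\begin{thm}\label{th:neg}
If $\cQ$ is admissible and $L(M,\cQ)$ embeds into $\cR$, then for every $K$ the program has a faulty run with at least $K$ special passes.
\end{thm}

Put $R=3K+3$ and $n=R+100$. Let $y^1,y^2,y^3$ be the $P_1$-primes, and apply Lemma~\ref{lem:levels} to $a$ and a set $Q\in\cQ$ that contains $y^1$.

\subsection{Technical lemmas}

Levels up to $15$ are \emph{low}, and levels from $50$ on are \emph{high}. A \emph{row} is now a stage in $S_k$ for some high $k$. When we assert that a generator hits a row, the level is low. Upper bounds on $F_k(s,t)$ are meant at a high level when we omit the subscript. By (L1), they persist when the level is lowered.

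Each use of (L2) or (L3) costs one level, so the conclusions of a lemma hold at a slightly lower high level than its hypotheses. Lemma~\ref{lem:horizon} costs $R+4$ levels, once. Lemma~\ref{lem:pass} is iterated, but accumulates no loss. Everything else fits within thirty levels.

A family $\cX$ as in (L3) is a \emph{cover}. The \emph{link over} a step $z$ is the pair $v_l,v_{l+1}$ of the resulting chain with $v_l<z\le v_{l+1}$. Its \emph{start} is $v_l$, and its \emph{side} is a member of $\cX$ that includes $F(v_l,v_{l+1})$. We use the following consequence of (L1) throughout: \emph{whatever hits a row at or before the start of a link, during that link, belongs to its side}.

A row $s$ is \emph{$\pi$-clean up to} a row $r$ if $F(s,r)$ contains nothing but $\pi$ and tokens. It is \emph{pure at} $c$ if $F(s,c)\subseteq[\pi]$. \emph{Twins} are two rows that are clean for distinct primes. A generator hits twins at a step if both precede the step and it hits the earlier one, and therefore both.

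\begin{lem}[Spawning]\label{lem:spawn}
Let $q\le q'$ be twins up to $r$ whose primes $\pi,\pi'$ lack the mode $\mu$, and let $\mu$ hit them at a step $c\le r$. For every prime $\sigma$ there is a row $w\in[q,c)$ that is $\sigma$-clean up to $r$ and has $F(w,c)\subseteq[\sigma,\mu]$. If $\cK$ is a set of modes other than $\mu$ that both $\pi$ and $\sigma$ lack, and $\cK\cap F(q,r)=\emptyset$, we can arrange that $\cK\cap F(w,r)=\emptyset$.
\end{lem}

\begin{proof}
Cover $F(q,r)$ by $[\sigma,\mu]$ and the sets $[\pi,p]$ with $p\notin\cK\cup\{\mu\}$. Cover $F(q',r)$ by $[\sigma,\mu]$ and the sets $[\pi',p]$ with $p\ne\mu$. In both chains the link over $c$ has side $[\sigma,\mu]$, as no other side contains $\mu$. Let $w$ be the earlier of the two starts. Anything that hits $w$ after $c$ belongs to a member of each cover.
\end{proof}

We say that $w$ is \emph{spawned} at $c$. There is a variant when $\mu\in G$ and $\pi,\pi'$ are $G$-primes. Then $a$ may be allowed in $F(q,r)$ or $F(q',r)$, since by (Q3) we can add to the cover a member of $\cQ$ that has the same prime and omits $\mu$. The conclusion is the same, except that $a$ may hit $w$ if it is allowed for both twins.

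A row $e$ is \emph{sharp} for $\mu$ at $c$ and level $i$ if $\mu$ hits it at step $c$ at level $i$, and $F(e,c)\subseteq[\pi,\mu]$ for a prime $\pi\notin\{C_\mu,D_\mu\}$ that lacks $\mu$. Thus spawning for such primes yields sharp rows. The next lemma says that for these rows the levels do not matter.

\begin{lem}[Sharp rows]\label{lem:sharp}
Let $e$ be sharp as above, and let $t\ge c$ be a row such that $F_{i+4}(e,t)$ contains nothing but $\pi$ and tokens. Then $F(e,t)=F_{i+4}(e,t)$, and this set is feasible.
\end{lem}

\begin{proof}
By (L2), $F_{i+1}(e,c)=[\pi,\mu]$. Suppose $g\in F(e,t)\setminus F_{i+4}(e,t)$, so that $g\notin[\pi,\mu]$. There is a prime $\pi'\ne\pi$ with $g\notin[\pi',\mu]$. This is clear unless $g$ is a token of a mode $\nu$, and then we take $\pi'\in\{C_\nu,D_\nu\}\setminus\{\pi\}$.

By (L2), the basic subsets of $F_{i+4}(e,t)$ cover $F_{i+3}(e,t)$. Among them replace $[\pi,\mu]$ by $[\pi',\mu]$. Now no member of the cover contains $g$, and none contains both $\pi$ and $\mu$. Take a chain at level $i+2$, and let $v$ be the start of the link over a step at which $g$ hits $e$ at the high level. That step is after $c$.

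If $F_{i+1}(e,v)\neq\emptyset$, then (L4) puts $g$ into the side of this link. If $F_{i+1}(e,v)=\emptyset$, then (L1) puts both $\pi$ and $\mu$ into it. Both cases are impossible. Feasibility now follows from (L2).
\end{proof}

\begin{lem}[Horizon and obligations]\label{lem:horizon}
There are rows $u<h_0\le\dots\le h_R$ and a step $c_0\le h_0$ with the following properties.
\begin{itemize}
\item[(a)] For each prime $\sigma$, some row in $[u,c_0)$ is $\sigma$-clean up to $h_R$. For the $V$-primes it can be chosen pure at $c_0$.
\item[(b)] Let $i<R$, and let $w\in[u,h_i]$ be clean up to $h_{i+1}$ for a $G$-prime. Then a mode of $G$ hits $w$ at level $6$ at some step $\le h_{i+1}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $a$ hit $s_0$ at level $0$ at step $T_0\le N$. For $l=2,3$ take a chain from $s_0$ to $N$ for the cover consisting of $[y^1]$, all $[y^l,p]$, and a member of $\cQ$ containing $y^l$. Let $N_1$ be the earlier of the ends of the two links over $T_0$. Both of these links have sides in $\cQ$.

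By (L2), $y^1$ hits $s_0$ at level $1$ at some step $\le T_0$, and there both links have side $[y^1]$. Let $z<T_0$ be the last step before $T_0$ at which both have side $[y^1]$, and let $w$ be the earlier start. Then $w$ is pure at $z$, and no prime but $y^1$ hits it up to $N_1$.

At each step in $(z,N_1]$, one of the two links omits $y^1$, and that link starts at or after $z$. In particular $z$ is the start of such a link, say in the chain for $l$. So $z$ is a row, and no prime but $y^l$ hits it up to $N_1$. Neither $w$ nor $z$ is hit by $o$.

Since $a$ hits $w$ at $T_0$, (L2) and (Q2) give a mode $\gamma\in P_1$ that hits $w$ at level $1$ at a step $c_0\in(z,T_0]$. The variant of Lemma~\ref{lem:spawn}, applied to $w$ and $z$, yields sharp rows $u\le u'$ for two distinct $P_1$-primes. Up to $N_1$ they are hit only by their own primes, by tokens, and by $a$. Let $T$ be the first step at which $a$ hits $u$ at level $5$. Then $c_0<T\le T_0$.

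Put $h_{-1}=u$. Suppose $u\le h_i<T$ and $o\notin F(h_i,N')$ for some row $N'\ge T$. For each $Q'\in\cQ$, take a chain from $h_i$ to $N'$ for the cover consisting of $Q'$ and all basic sets that omit $a$. Its link over $T$ has side $Q'$. Let $h_{i+1}$ be the latest start of these links; the end of its link serves as the next $N'$.

In $(h_{i+1},T]$, a row $\le h_i$ is hit only by generators common to all members of $\cQ$. By (Q1) and (Q3) these include no prime and no mode of a gadget. Hence $c_0\le h_0$. Part (b) also follows: $a$ hits the given row at level $5$ at $T$, and we apply (L2) and (Q2).

By Lemma~\ref{lem:sharp}, $a\notin F(u,h_R)$. Spawning from $u,u'$ at $c_0$, by the variant again, gives (a).
\end{proof}

From now on all rows are $\ge u$. Cleanness is meant up to $h=h_R$ unless another bound is given.

\subsection{Locks}

\begin{lem}[Locks]\label{lem:lock}
Let $\mu$ lock $\nu$, and let $e\le e'$ be twins up to $r$ that are sharp for $\mu$ at $c$ and level $i$. Suppose that the prime $\pi$ of $e$ lacks $\nu$ and every mode that unlocks $\nu$. If $\nu$ hits $e$ at level $i+4$ at a step $z\le r$, then a mode that unlocks $\nu$ hits $e$ at level $i+4$ at a step in $(c,z)$.
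\end{lem}

\begin{proof}
Suppose not, and write $C,D$ for $C_\nu,D_\nu$. Since $\nu\notin[\pi,\mu]$, we have $z>c$.

For $\sigma=C,D$, cover $F(e,r)$ by $[\sigma,\nu]$ and the sets $[\pi,p]$ with $p\neq\nu$. The link over $z$ has side $[\sigma,\nu]$. This omits $\mu$, so the link starts at or after $c$. Let $r_1$ be the later of the two starts. In $(r_1,z]$, rows before $c$ are hit only by members of $[C,\nu]\cap[D,\nu]$, that is, only by tokens other than $\nu''$.

By Lemma~\ref{lem:sharp}, $F(e,r_1)$ contains no mode that unlocks $\nu$. Spawn rows $w_C,w_D$ at $c$, clean up to $r_1$ for $C$ and $D$, with the same property. Let $w$ be the earlier one and $\sigma$ its prime. It is sharp.

\emph{Claim.} Let $r_2\in[c,r_1]$ be a row with $\nu',\nu''\notin F(w,r_2)$, and let $\rho\in\{C,D\}$. Then some row $v\in[w,c)$ is $\rho$-clean up to $r_1$ and has $\nu',\nu''\notin F(v,r_2)$.

Indeed, cover the feasible set $F(w,r_2)$ by its basic subsets, replacing $[\sigma,\mu]$ by $[\rho,\mu]$. No member of this cover contains $\nu'$ or $\nu''$, and the link over $c$ has side $[\rho,\mu]$. Let $v$ be the earlier of its start and $w_\rho$. This proves the claim.

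Next we show that $\nu',\nu''\notin F(w,r_1)$. Otherwise, by Lemma~\ref{lem:sharp}, there is a first step $z'\in(c,r_1]$ at which one of them hits $w$ at level $i+4$. Cover $F(w,r_1)$ by $[D,\nu']$, $[C,\nu'']$, $[D,\nu]$ and all sets $[\sigma,p]$ that contain none of $\nu,\nu',\nu''$.

The link over $z'$ has side $[D,\nu']$ or $[C,\nu'']$. So it starts at a row $r_2\ge c$. Its side contains the token $p\in\{\nu',\nu''\}$ that hits $w$, but not the prerequisite of $p$. By the choice of $z'$ and Lemma~\ref{lem:sharp}, the claim applies to $r_2$ and the guard $\rho$ of $p$. The resulting row $v$ is hit by $p$ at $z'$. But $F(v,z')$ contains no prime other than $\rho$, and omits the prerequisite of $p$. This contradicts (L2).

So the claim applies to $r_1$ and $\rho=C$. The resulting row $v\ge e$ is hit by $\nu$ at $z$. It is $C$-clean through step $z$, and $\nu''\notin F(v,z)$. This contradicts (L2) again.
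\end{proof}

By looking at a first hit we obtain the following consequence.
\begin{itemize}
\item[$(\dagger)$] Let $e\le e'$ be as in the lemma. Let $\cK$ be a set of modes that $\mu$ locks and $\pi$ lacks, and that contains every mode unlocking one of its members. Then no member of $\cK$ hits a row $\le e$ at level $i+4$ at a step in $[c,r]$.
\end{itemize}

\begin{lem}[Forcing]\label{lem:force}
Let $\mu$ hit twins $q\le q'$, clean up to $r$ for primes that lack $\mu$, at a step $c\le r$. Let $G$ be a gadget with $\mu\notin G$, some mode of which is locked by $\mu$. Suppose that every mode unlocking a member of $G$ is lacked by the prime of $q$ and is not in $F(q,r)$. Then some row $w\in[q,c)$ is clean up to $r$ for a $G$-prime and pure at $c$, and $F(w,r)$ contains no mode of $G$ locked by $\mu$.
\end{lem}

\begin{proof}
For each such mode $\nu$, spawn sharp twins for $C_\nu,D_\nu$ that avoid the modes unlocking $\nu$. By Lemmas~\ref{lem:lock} and~\ref{lem:sharp}, the earlier twin $e$ has $\nu\notin F(e,r)$. From these twins spawn a row for a $G$-prime, with $\cK=\{\nu\}$. It is pure at $c$ because $G$-primes do not lack $\mu$. Let $w$ be the earliest of the rows obtained.
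\end{proof}

\subsection{Passes}

\begin{lem}[Writing]\label{lem:write}
Let $\mu$ be a reading mode of channel $j$, or a mode of $V$ with $j=0$. Let $\omega$ be the mode of $W_j$ that $\mu$ does not lock. Suppose that $\mu$ hits twins $q\le q'$, whose primes lack $\mu$, at a step $c\le h_i$ with $i<R$. Then there are twins in $[q,c)$ with $W_j$-primes, spawned from $q,q'$, which $\omega$ hits at level $6$ at a step $d\in(c,h_{i+1}]$.

If $\bar\mu,\bar\omega,\bar c$ is a second instance for the same $j$, with $\bar\omega\neq\omega$ and $c<\bar c$, then $d<\bar c$ and the new twins of the second instance are $\ge d$.
\end{lem}

\begin{proof}
Spawn twins with $W_j$-primes at $c$. Let $w$ be the earliest of these and the row given by Lemma~\ref{lem:force}. Then $w$ is clean and pure at $c$, and no mode of $W_j$ other than $\omega$ hits it up to $h$. By Lemma~\ref{lem:horizon}(b), $\omega$ hits it at a step $d\in(c,h_{i+1}]$.

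Let $\bar w$ be the corresponding row of the second instance. If $\bar w\le w$, then $\bar\omega$ would hit $w$, so $w<\bar w$. If $\bar w<d$, then $\omega$ would hit $\bar w$. So $d\le\bar w<\bar c$.
\end{proof}

The next lemma is what prevents levels from being used up.

\begin{lem}[Fresh twins]\label{lem:fresh}
For each step $z\in(c_0,h]$ there are twins before $z$ that are pure at $z$, with both primes in $P_1$ or both in $P_2$. Their level is just one below that of the rows in Lemma~\textup{\ref{lem:horizon}(a)}.
\end{lem}

\begin{proof}
Let $y$ be a $P_1$-prime and $y'$ a $P_2$-prime. Every token belongs to $[y]\cup[y']$. So these two sets form a cover for the $y$-clean row of Lemma~\ref{lem:horizon}(a), up to $h$. This gives nine chains.

For each of the six primes $y$, let $w_y$ be the earliest start of a link over $z$ with side $[y]$, or $\infty$ if there is none. List the primes in order of $w_y$, and stop when two primes $y_1,y_2$ of the same gadget have appeared. Two primes $y_3,y_4$ of the other gadget have not yet appeared.

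For $l=1,2$, the links over $z$ in the chains for $y_l,y_3$ and for $y_l,y_4$ both start at or after $w_{y_l}$. So $w_{y_l}$ is finite, and after $z$ it is hit only by $y_l$ and tokens. Thus $w_{y_1},w_{y_2}$ are the required twins.
\end{proof}

A \emph{configuration} on channel $j$ with word $b_1\dots b_m$ and time $t_0$ consists of the following. Consecutive letters of the word are required to differ.
\begin{itemize}
\item[(C1)] Steps $c_1<\dots<c_m\le t_0$ and twins $e_l\le e_l'$ with primes $x_j,x_j'$. The $l$th twins are sharp at $c_l$ and level $6$ for a mode that writes $b_l$ on channel $j$, and $c_l\le e_{l+1}$.
\item[(C2)] Twins $q,q'\in[e_m,t_0)$ with primes $x_j,x_j'$.
\end{itemize}
It must also satisfy:
\begin{itemize}
\item[(C3)] No reading mode of channel $j$ and parity $1$ hits any $e_l$ at level $10$ at a step $\le t_0$.
\end{itemize}

\begin{lem}[Passes]\label{lem:pass}
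Given a configuration on channel $j$ with time $t_0\le h_i$, where $i\le R-2$, there is a pass of channel $j$ that consumes its word. There is also a configuration on channel $j+1$ for the word written by this pass. Its time $t_1$ lies in $(t_0,h_{i+1}]$, and the last mode of the pass hits $e_1$ at level $10$ at step $t_1$.
\end{lem}

\begin{proof}
Hits by reading modes are at level $10$ throughout.

\emph{Finding the pass.} Some final mode of channel $j$ hits $e_1$ at a step $t_1\le h_{i+1}$. Otherwise Lemmas~\ref{lem:sharp} and~\ref{lem:force}, with $G=U_j$ and $r=h_{i+1}$, give a row that contradicts Lemma~\ref{lem:horizon}(b). By (C3), $t_1>t_0$.

We now work backward from this hit. Suppose that $I^1$ hits $e_l$ at a step $z$, so that $z>t_0$ by (C3).
\begin{itemize}
\item If $I$ reads $b_l$, stop if $l=m$. Otherwise pass to $e_{l+1}$, which is also hit at $z$. Note that $I$ does not read $b_{l+1}$.
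\item If $I$ does not read $b_l$, apply Lemma~\ref{lem:lock} twice. The mode $I^0$ hits $e_l$ before $z$, and still earlier $\bar I^1$ hits $e_l$ for some $\bar I\to I$. Continue with that hit.
\end{itemize}
This process ends, and it yields a pass $I_1\dots I_s$ that consumes the word. The modes $I_1^1,I_2^0,I_2^1,\dots,I_s^1$ hit rows $\le e_m$ at strictly increasing steps in $(t_0,t_1]$. Hence they hit $q,q'$.

\emph{The new word.} Apply Lemma~\ref{lem:write} to each of these hits on $q,q'$. For each mode $\tau$ in the list except the last, $\omega_\tau$ hits twins with $W_j$-primes at a step between that of $\tau$ and that of the next mode. These twins are no earlier than the corresponding step for the preceding mode. Whenever $\tau$ writes a letter, spawn from them twins with primes $x_{j+1},x_{j+1}'$. This gives (C1).

\emph{The new twins.} Let $d_0$ be the step at which the last letter is written, and $d_1,\dots,d_4$ the next four of these $\omega$-steps. They exist and precede $t_1$, because the pass ends with three instructions that write nothing.

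At each $d_l$ with $l\ge1$, spawn twins for the pairs of the two $\gamma$-modes locked there. By $(\dagger)$, those modes hit no row $\le d_{l-1}$ from step $d_l$ on. Parities alternate. So no mode of $P_1\cup P_2$ hits a row $\le d_0$ from $d_2$ on, or a row $\le d_2$ from $d_4$ on.

Take the twins of Lemma~\ref{lem:fresh} for $z=d_2$. By Lemma~\ref{lem:horizon}(b), a mode of their gadget hits them after $d_2$. Therefore they lie after $d_0$, and this hit comes before $d_4$. Spawn from them twins with primes $x_{j+1},x_{j+1}'$. This gives (C2).

\emph{No early reading.} Suppose that a mode $I^1$ of channel $j+1$ hits one of the new rows in (C1) at a step $z\le t_1$. By Lemma~\ref{lem:lock}, $I^0$ hit the same twins earlier. By Lemma~\ref{lem:write}, $\omega_{I^0}$ hits twins after the old row $e_1$ at a step $d<z$. Spawn from them twins with primes $x_j,x_j'$.

The mode $\omega_{I^0}$ locks all reading modes of channel $j$. By $(\dagger)$, none of them hits $e_1$ after $d$. But $I_s^1$ does so at $t_1$. This contradiction gives (C3).

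\emph{Levels.} The new twins in (C2) are spawned from those of Lemma~\ref{lem:fresh}, so their level does not depend on the old configuration. The new twins in (C1) are obtained from the old twins in (C2) by two spawnings, and the old rows in (C1) serve only to locate hits. So no loss accumulates when the lemma is iterated.
\end{proof}

\subsection{Final verification}

\begin{proof}[Proof of Theorem~\ref{th:neg}]
Suppose that twins with $V$-primes are pure at a step $c\le h_i$, where $i\le R-2$. By Lemma~\ref{lem:horizon}(b), a mode of $V$ hits them at a step in $(c,h_{i+1}]$. By Lemma~\ref{lem:write}, $\omega_*$ then hits twins with $W_0$-primes at a step $c^*\in(c,h_{i+2}]$.

Apply this first to the rows of Lemma~\ref{lem:horizon}(a), and spawn twins with primes $x_1,x_1'$ at $c^*$. Using them for both (C1) and (C2), we get a configuration on channel $1$ with word $*$ and time $c^*\le h_2$. Iterating Lemma~\ref{lem:pass} from it produces a faulty run.

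We claim that from any configuration with time $\le h_i$, where $i\le R-4$, the iteration reaches a special pass, and that the configuration after this pass has time $\le h_{i+3}$. Spawn twins with $V$-primes at the first step $c_1$ of the given configuration, and obtain $c^*\in(c_1,h_{i+2}]$ as above.

Consider any configuration, on a channel $j$, whose first step precedes $c^*$, and let $e\le e'$ be its first twins. If the twins hit by $\omega_*$ at $c^*$ are $\ge e$, spawn from them twins with primes $x_j,x_j'$. Otherwise $\omega_*$ hits $e,e'$ at $c^*$, and we spawn from these instead. In either case we get twins $\ge e$ that are sharp for $\omega_*$.

Now $\omega_*$ locks all regular reading modes of channel $j$, and only such modes unlock them. By $(\dagger)$, none of them hits $e$ at level $10$ from $c^*$ on. So if the pass given by Lemma~\ref{lem:pass} is regular, the next configuration again has its time, and hence its first step, before $c^*$.

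Times increase strictly and there are only finitely many steps. So a special pass occurs, starting from a configuration with time $\le h_{i+2}$. This proves the claim. Since $R=3K+3$, we may apply the claim $K$ times in succession, starting with $i=2$.
\end{proof}

Theorems~\ref{th:embed}, \ref{th:pos} and~\ref{th:neg}, together with Lemma~\ref{lem:prog}, give parts (1) and (2) of the Main Theorem. An algorithm for Question~\ref{qu:lep} would therefore decide the halting problem.

\end{document}
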